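\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathsf H}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Grain boundaries in the Potts model]{Motion by curvature of the grain boundaries\\ in the two dimensional Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the $q$-state Potts model on the square lattice under zero temperature heat-bath dynamics, started from a macroscopic partition into grains with monotone edges and any number of triple junctions. We prove that under diffusive scaling, and until the first change of topology, the grain boundaries follow an anisotropic curvature flow of networks. The junctions move and obey a singular law: two of the three edges meet at a right angle, along the axes of the lattice. Every limit point is a classical solution. The limit is unique under an explicit condition on the initial angles, which holds for instance for networks with angles of $120^\circ$ in general position. The proof goes through the hydrodynamic limit of a system of exclusion processes, one for each edge, whose endpoints move by annihilation of steps.
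\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Potts model at low temperature is the standard lattice model for the growth of grains in a polycrystal \cite{ASGS}. Its use rests on the expectation that, on large scales, grain boundaries move by curvature, as in the theory of Mullins \cite{Mu}. For two colours and zero temperature this is a theorem: following Spohn \cite{Sp}, Lacoin, Simenhaus and Toninelli \cite{LST1,LST2} proved that a smooth droplet follows an anisotropic curve shortening flow. With three or more colours the boundaries form a network, and the equation for the edges must be completed by a law for the triple junctions. On the square lattice one does not expect the classical angles of $120^\circ$. Simulations show instead T-shaped junctions that pin the boundaries \cite{HGSG,OKR}.

The closest earlier result is due to Valle \cite{V}, who built on work of Landim, Olla and Volchan \cite{LOV}. He treats a single junction, one of whose edges is a straight half-line along which the junction slides. The model then reduces to one zero range process with a defect at a fixed site. To our knowledge, no scaling limit was known when all three edges fluctuate, or when there are several junctions. Network flows have been derived from deterministic approximations \cite{LO,LS}. Their well-posedness theory \cite{BR,MNT,KNP,BK} concerns flows in which one surface tension both drives the edges and balances the junctions, which will not be the case here.

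In this paper we identify the junction law and prove convergence to the corresponding flow. We now define the model.

Divide the plane into square cells of side $1/N$. A configuration is a $\Z^2$-periodic assignment of colours in $\{1,\dots,q\}$ to the cells. At rate $N^2$ each cell, together with its periodic copies, takes a colour chosen uniformly among the most frequent colours of its four neighbours. This is the zero temperature heat-bath dynamics of the Potts model, in the diffusive scale. We denote the process by $\sigma^N_t$ and its generator by $\mathcal L_N$.

A \emph{network} is a $\Z^2$-periodic graph embedded in the plane, with all vertices of degree three, whose quotient on the torus is finite and has no loops or multiple edges. Its vertices are the \emph{junctions} and its faces are the \emph{grains}. The grains are coloured periodically, with different colours on the two sides of each edge. An edge oriented away from an endpoint is an \emph{arm} of that junction.

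We consider networks with monotone edges. This means that each arm has a label $\omega\in\{+,-\}^2$, reversed with the orientation, such that $\omega^1x^1$ and $\omega^2x^2$ are nondecreasing along it. We parametrize the arm by $s=\omega^1x^1+\omega^2x^2$ and write it as $X(s)$. The functions
$$
\rho^i=\omega^i\,\partial_sX^i\ge0,\qquad \rho^1+\rho^2=1,
$$
are the densities of horizontal and of vertical steps. Our first hypothesis on the initial network $\Gamma_0$ is the following.
\begin{itemize}
\item[(P1)] At each junction, and for $i=1,2$, the three signs $\omega^i$ are not all equal.
\end{itemize}
Thus exactly two arms have the same sign $\omega^i$. We call them the \emph{$i$-pair}. When discussing a junction we always reflect the axes so that both pairs have the sign $+$. There are then two types.
\begin{itemize}
\item[I.] The arms $0,1,2$ have labels $(+,+)$, $(+,-)$, $(-,+)$. The $i$-pair is $\{0,i\}$.
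\item[II.] Arm $0$ has label $(-,-)$. Arms $1$ and $2$, the \emph{twins}, have label $(+,+)$, and arm $1$ lies above arm $2$. Both pairs are $\{1,2\}$.
\end{itemize}
Let $J=(J^1,J^2)$ be the position of the junction, and let $r^i_a$ be the value of $\rho^i$ on arm $a$ at the junction.

A \emph{flow} is a continuous family of networks $(\Gamma_t)_{0\le t<T^*}$ with fixed graph and labels and with the following properties. For $t>0$ each edge solves
\begin{equation}\label{eq:heat}
\partial_tX=\tfrac12\,\partial_s^2X ,
\end{equation}
and $\partial_sX$ is continuous in $(t,s)$ up to the junctions. At each junction, $J^1$ and $J^2$ are nondecreasing in time, and for $t>0$
\begin{equation}\label{eq:law}
r^i_a\,r^i_b=0\qquad\text{for the $i$-pair }\{a,b\},\quad i=1,2 .
\end{equation}
The flow is \emph{maximal} if $T^*=\infty$, or if $\Gamma_t$ converges as $t\uparrow T^*$ to a figure in which some edges with no common endpoint have a common point. This happens for example when an edge shrinks to a point.

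Equation \eqref{eq:heat} says that the normal velocity is the curvature times $\frac12(|\cos\theta|+|\sin\theta|)^{-2}$, where $\theta$ is the angle of the tangent. This is the velocity of \cite{LST1,LST2}. The law \eqref{eq:law} says that \emph{two arms leave the junction along the axes, at a right angle, and the third leaves in the closed opposite quadrant}. Equivalently, the three tangents $\mathbf t_a$ satisfy the balance of forces $0\in\sum_a\partial\|\cdot\|_1(\mathbf t_a)$ for the $\ell^1$ length. So the edges are driven by entropy, while the junctions are balanced by energy.

The remaining hypotheses are as follows.
\begin{itemize}
\item[(P2)] The edges of $\Gamma_0$ are $C^{1,\gamma}$ up to their ends, for some $\gamma>0$. At junctions of type I, $r^1_1<1$ and $r^2_2<1$. At junctions of type II, the twins have distinct tangents, that is, $r^1_1+r^2_2<1$.
\item[(P3)] The interfaces of $\sigma_0^N$ form a network of lattice paths with the graph, labels and colours of $\Gamma_0$. Each path converges to the corresponding edge of $\Gamma_0$ in the Hausdorff distance.
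\item[(P4)] Each junction of $\Gamma_0$ satisfies \eqref{eq:law}, or is of type II, or is of type I with $r^1_1<r^1_0$ and $r^2_2<r^2_0$.
\end{itemize}

Hypotheses (P1) and (P2) hold whenever the grains are convex polygons with angles less than $180^\circ$, as in a generic Voronoi tessellation. Configurations as in (P3) are obtained by rounding the edges. Hypothesis (P4) holds at a junction with three angles of $120^\circ$ and no tangent parallel to an axis, and therefore at all nearby ones. Indeed, if arm $0$ makes the angle $\theta$ with the horizontal, then $30^\circ\le\theta\le60^\circ$, and the two inequalities read $\theta<60^\circ$ and $\theta>30^\circ$.

Given a flow, let $\mathcal E_N(T,\eps)$ be the event that, for all $t\le T$, every cell at distance more than $\eps$ from $\Gamma_t$ has in $\sigma^N_t$ the colour of the grain of $\Gamma_t$ that contains it.

\begin{theorem}\label{th:main}
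Assume {\rm(P1)--(P3)}.
\begin{itemize}
\item[(i)] Every subsequence has a further subsequence along which the processes $\sigma^N$ can be coupled with a random maximal flow $(\Gamma_t)_{t<T^*}$, starting from $\Gamma_0$ and with $T^*>0$, so that the following holds almost surely. For all $T<T^*$ and $\eps>0$, the event $\mathcal E_N(T,\eps)$ occurs for all large $N$.
\item[(ii)] If {\rm(P4)} also holds, there is exactly one maximal flow starting from $\Gamma_0$, and
$$
\lim_{N\to\infty}\PP\big[\mathcal E_N(T,\eps)\big]=1\qquad\text{for all }T<T^*,\ \eps>0 .
$$
\end{itemize}
\end{theorem}

For $q\ge3$ the dynamics is not attractive, so the comparison arguments of \cite{LST1,LST2} are not available. As in \cite{Sp}, we view each edge as a symmetric exclusion process. A junction advances when two of its arms begin with the same step, and this step is then handed to the third arm. We obtain a system of exclusion processes with moving boundaries, in the spirit of \cite{CS,LV}, but coupled along a graph.

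At a junction of type I we derive \eqref{eq:law} from the fact that two independent exclusion processes would often begin with the same step, while two arms never do. At a junction of type II the twins can touch and cut small pieces off the grain between them. Their distance solves the Stefan problem that Lacoin \cite{La} found for polymer pinning, and we identify its boundary condition by a balance of area, an idea also used there. We then show that weak solutions are regular, although the arm that realizes \eqref{eq:law} may change with time. Uniqueness follows from boundary integral equations, a classical tool for Stefan problems \cite{F}.

\begin{remark}
The flow has its own von Neumann--Mullins law. By integrating the normal velocity, one finds that the area of a bounded simply connected grain has derivative $-2+\frac12\sum_j\Theta_j$. Here $\Theta_j$ is the integral of $(|\cos\theta|+|\sin\theta|)^{-2}$ over the exterior angle at the $j$th junction of the grain, and \eqref{eq:law} gives $0\le\Theta_j\le1$. Hence a grain with four sides never grows, and a grain with three sides loses area at rate at least $1/2$.
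\end{remark}

\begin{remark}
The equations do not determine the motion for all initial angles. Take three half-lines forming a junction of type I with $r_0^1=r_0^2=1/2$ and $r^1_1=r^2_2=k$. Let $\lambda$ be the ratio of the standard Gaussian density to its tail. The self-similar solution of the heat equation on $\{s>c\sqrt t\}$ with initial value $ks$ and boundary value $a\sqrt t$ has a boundary slope with the sign of $k\lambda(c)-a$. Therefore
$$
J(t)=\big(k\lambda(c),\,k\lambda(-c)\big)\sqrt t,\qquad c=k\,[\lambda(c)-\lambda(-c)],
$$
gives a solution when $c$ is small. Arm $0$ stays monotone because $\lambda(z)>z$. A small $c\neq0$ determines $k$, which is close to $\pi/4$, and then $c$, $-c$ and $0$ give three different solutions. In this example one grain has an angle larger than $180^\circ$. We do not know whether (P4) can be dropped when all angles are less than $180^\circ$.
\end{remark}

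\begin{remark}
We do not treat non-monotone edges or the continuation of the flow after $T^*$. Nor do we treat the Metropolis rule, which allows additional moves at a junction. The geometry of \cite{V} is a junction of type II with one straight twin. There the heat-bath rule has the same transitions as Valle's dynamics, and \eqref{eq:law} is his condition of zero density at the origin.
\end{remark}

Section \ref{sec:hydro} describes the system of exclusion processes and states its hydrodynamic limit, which is proved in Section \ref{sec:proof}. Section \ref{sec:pde} establishes regularity and uniqueness for the limiting equations. Theorem \ref{th:main} is deduced in Section \ref{sec:potts}.

\section{Hydrodynamics of a network of exclusion processes}\label{sec:hydro}

Distances are measured in the $\ell^1$ norm. We write $\HH=\partial_t-\frac12\partial_s^2$ and call a function \emph{caloric} if $\HH f=0$. The parameter at which arm $a$ starts is denoted by $s_a(t)$. Thus
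\begin{equation}\label{eq:starts}
\begin{array}{llll}
\text{type I:}& s_0=J^1+J^2,& s_1=J^1-J^2,& s_2=J^2-J^1;\\[2pt]
\text{type II:}& s_1=s_2=J^1+J^2. &&
\end{array}
\end{equation}
When only one arm, or a pair of twins, is under discussion, we write $s(t)$.

\subsection{The system}

A \emph{lattice network} is a family of monotone paths on $N^{-1}\Z^2$ with the graph and labels of $\Gamma_0$. We require that the three first steps at each junction be distinct. Twins may touch or overlap, without crossing, and there are no other intersections apart from the junctions. Colouring the regions as in $\Gamma_0$ gives a spin configuration. The grain between two twins may be disconnected.

A family of edges is \emph{$\delta$-separated} if the edges that meet any given set of diameter at most $\delta$ have a common endpoint. It is \emph{separated} if this holds for some $\delta>0$. Every network is separated. A flow with $T^*<\infty$ is maximal exactly when it has a limit at $T^*$ that is not separated. Let $\tau_N$ be the first time at which the interfaces of $\sigma^N_t$ are not $10/N$-separated.

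A vertex of a path is \emph{free} if its two neighbours along the path lie on no other path. For two twins put
$$
w(s)=X_1^2(s)-X_2^2(s)\ge 0,
$$
extended by zero to the left of their starting parameter. This function is $1$-Lipschitz. Let $\Delta_N$ be the discrete Laplacian of mesh $1/N$.

\begin{lemma}\label{lem:micro}
Up to time $\tau_N$ the configuration is a lattice network $\Gamma^N_t$, which evolves as follows.
\begin{itemize}
\item[(a)] The two steps adjacent to a free vertex are interchanged at rate $N^2/2$, and no other transition moves this vertex.
\item[(b)] At a junction of type I, the first two steps of an arm are interchanged at rate $N^2/2$, unless this would make its first step equal to that of another arm. In that case the rate is $N^2$. The common step is then deleted from both arms and added, reversed, to the third.
\item[(c)] A junction of type II moves only when the twins acquire a common initial segment, which is then transferred to arm $0$. If the lattice network is $\delta$-separated, with $\delta\ge10/N$, then for $s\le s_1+\delta/2$
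\begin{equation}\label{eq:wmicro}
\mathcal L_Nw(s)\le\tfrac12\Delta_Nw(s)-\tfrac N2\,\one\{s=s_1\}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
By separation, a cell and its neighbours meet only the three grains around a single junction, and these have distinct colours. Hence some colour occurs twice among the four neighbours, and the cell can change only to such a colour.

Suppose that the junction is of type I, and place it at the origin. A cell that can change has two sides on the same arm. By monotonicity they are consecutive steps, and the flip interchanges them. Let $z$ be the new vertex. If $z$ lies on no other arm, the two remaining neighbours have the colour of the cell. This is a tie, and the rate is $N^2/2$.

If $z$ lies on another arm, it lies on the half-axis shared by the two quadrants. Both arms then follow this half-axis from the origin, one up to $z$ and the other up to the vertex preceding $z$. Since first steps are distinct, that vertex is the origin. The two remaining neighbours now have different colours, so the rate is $N^2$, and the result is the move described in (b).

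Suppose that the junction is of type II. Prolong both twins backwards by arm $0$. We get two ordered up-right paths, with a colour $B$ above the first, a colour $C$ below the second, and a colour $A$ between them. In the order $B>A>C$, the colours are nonincreasing to the right and downwards. So if two neighbours of a cell share a colour different from its own, they are the upper and left neighbours, or the lower and right ones. The flip therefore interchanges two steps of one or both paths, and preserves their order. At a free vertex, and on arm $0$, it is decided by a tie, as above.

The integer $Nw(s)$ counts the cells of colour $A$ on the antidiagonal of parameter $s$. A new such cell needs a neighbour of colour $A$ on each of the two adjacent antidiagonals. Hence the junction cannot recede, and it moves only when the first cell of colour $A$ disappears.

If $w(s\pm1/N)$ are both positive, the two vertices of parameter $s$ are free, and \eqref{eq:wmicro} is an equality. Otherwise no cell of colour $A$ is created on this antidiagonal. An existing one is removed at rate $N^2$, unless it has two neighbours of colour $A$. Up to reflection, the possible values of $Nw$ at $s-1/N$, $s$, $s+1/N$ give
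$$
\begin{array}{c|ccccc}
 &(0,0,0)&(0,0,1)&(0,1,0)&(0,1,1)&(0,1,2)\\ \hline
N^{-1}\mathcal L_Nw(s)&0&0&-1&-1&0\\
(2N)^{-1}\Delta_Nw(s)&0&1/2&-1&-1/2&0
\end{array}
$$
The second case is the one that occurs at $s=s_1$. This proves \eqref{eq:wmicro}.
\end{proof}

In particular $J^1$ and $J^2$ are nondecreasing. Each step of a junction removes two steps from the paths and adds one. Hence \emph{the total displacement of the junctions is bounded by the initial total length}, uniformly in $N$ and in time. We freeze $\Gamma_t^N$ at time $\tau_N$.

\subsection{Weak solutions of the hydrodynamic equations}

For a family of networks put
$$
r_a^{i,\eps}(t)=\frac1\eps\int_0^\eps\rho_a^i(t,s_a(t)+u)\,du .
$$
A \emph{weak flow} is a continuous family of networks $(\Gamma_t)_{0\le t<T^*}$, with fixed graph and labels, such that:
\begin{itemize}
\item[(W1)] each edge is caloric between its ends;
\item[(W2)] at each junction, $J^1$ and $J^2$ are nondecreasing;
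\item[(W3)] for every $T<T^*$, as $\eps=2^{-n}\to0$,
$$
\int_0^Tr_0^{i,\eps}\,r_i^{i,\eps}\,dt\to0\quad\text{(type I, $i=1,2$)},\qquad
\int_0^T\big(r_1^{1,\eps}+r_2^{2,\eps}\big)\,dt\to0\quad\text{(type II)}.
$$
\end{itemize}
Maximality is defined as for flows. For ordered twins, \eqref{eq:law} is equivalent to $r^1_1=r^2_2=0$, so every flow is a weak flow.

\subsection{The hydrodynamic behavior}

Convergence of networks means convergence of each edge in the Hausdorff distance. For monotone edges this is the same as convergence of the ends together with uniform convergence of the parametrizations.

\begin{theorem}\label{th:hydro}
Assume {\rm(P1)} and {\rm(P3)}. Every subsequence has a further subsequence along which the processes $\Gamma^N$ can be coupled so that, almost surely, they converge locally uniformly on $[0,T^*)$ to a random maximal weak flow with $T^*>0$.
\end{theorem}

\begin{theorem}\label{th:pde}
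If $\Gamma_0$ satisfies {\rm(P1)} and {\rm(P2)}, every weak flow starting from $\Gamma_0$ is a flow. If $\Gamma_0$ also satisfies {\rm(P4)}, any two flows starting from $\Gamma_0$ agree as long as both are defined.
\end{theorem}

\section{The proof of the hydrodynamic limit}\label{sec:proof}

We first construct the limit and verify all its properties except (W3) at junctions of type I. That condition is proved in Section \ref{sec:typeI}.

\subsection{Tightness}

For an edge and a smooth function $\phi$ with compact support, Lemma \ref{lem:micro} shows that
$$
\frac1N\sum_s\phi(s)\int_0^{t\wedge\tau_N}\one\{s\text{ is free at time }u-\}\,\big\{dX^N_u(s)-\tfrac12\Delta_NX^N_u(s)\,du\big\}
$$
is a martingale. Its jumps are $O(N^{-2})$ and occur at rate $O(N^3)$, so its quadratic variation has mean $O(t/N)$. The same holds for the martingale obtained by compensating the jumps of $N^{-1}\sum_s\phi(s)w(s)$, at the parameters where $w$ is defined.

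The $\Gamma^N_t$ take values in a compact set of possibly degenerate networks. By Skorohod's representation theorem, along a subsequence we may assume that the following holds almost surely. The sequence $\Gamma^N_t$ converges for every rational $t$. Moreover, the martingales above tend to zero locally uniformly, for all $\phi$ in a countable family that is dense in $C^2_c(I)$ for every open interval $I$.

We fix such a realization for the rest of this subsection. Since the paths are $1$-Lipschitz in $s$, we have:
\begin{itemize}
\item[(F)] If the vertices with parameter in a fixed interval $I$ are free during bounded time intervals $[t_N,t_N']$, then $X^N$ is asymptotically equicontinuous on $[t_N,t_N']\times I$, and its uniform limits are caloric.
\end{itemize}

Given a network $\Gamma$, choose $\ell>0$ and a neighbourhood $\mathcal U$ of $\Gamma$ with the following properties. Every lattice network in $\mathcal U$ is $6\ell$-separated, and its junctions are within $\ell/4$ of those of $\Gamma$. Its twins have no contact at distance more than $\ell/4$ from their junction.

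\begin{lemma}\label{lem:nojump}
Let $\Gamma$ be a network, and let $t_N\le t_N'$ be bounded sequences with $t_N'-t_N\to0$. If $\Gamma^N_{t_N}\to\Gamma$, then $\Gamma^N_{t'_N}\to\Gamma$.
\end{lemma}

\begin{proof}
Replace $t_N'$ by the first exit time from $\mathcal U$ after $t_N$, if that is earlier. It suffices to treat the new sequence, since the conclusion then shows that no exit took place.

Consider twins that start at the parameter $s_*$ in $\Gamma$, and let $0<a<\ell$. At time $t_N$ we have $w\ge c$ on $I=[s_*+a,s_*+\ell]$ for some $c>0$ and all large $N$. Until $w$ falls to $c/2$ somewhere in $I$, the vertices in the interior of $I$ are free. By (F) this does not happen before $t'_N$. So the junction and all the contacts stay at parameters below $s_*+a$. As $a$ is arbitrary, the junction moves by $o(1)$.

Consider a junction of type I. Since $s_0$ is nondecreasing, at any time $t\in[t_N,t'_N]$ the vertices of arm $0$ in an interval just beyond $s_0(t)$ have been free since $t_N$. By (F), $J(t)$ is within $o(1)$ of arm $0$ of $\Gamma$.

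Now take the time $t$ at which $|s_1(t)-s_1(t_N)|$ is largest. Since $s_2=-s_1$, either $s_1$ or $s_2$ is then at its maximum, and the same reasoning places $J(t)$ within $o(1)$ of arm $1$ or arm $2$ of $\Gamma$. The arms of $\Gamma$ meet only at the junction, so $J(t)-J(t_N)\to0$. Thus $s_1$ varies by $o(1)$ on the whole time interval. By (F), $J(t_N')$ is within $o(1)$ of both arms $0$ and $1$, and so $J(t'_N)-J(t_N)\to0$.

All parameters at positive distance from the ends therefore remain free, and (F) concludes the proof.
\end{proof}

\begin{lemma}\label{lem:local}
Suppose that $\Gamma^N_{t_*}$ converges to a network $\Gamma$. There is $\theta>0$ such that $\Gamma^N$ converges uniformly on $[t_*,t_*+\theta]$ to a continuous family of networks. This family satisfies {\rm(W1)}, {\rm(W2)}, and {\rm(W3)} at junctions of type II.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:nojump} we can choose $\theta$ so that, for large $N$, the process stays in $\mathcal U$ during a slightly longer time interval. The coordinates of the junctions are monotone and converge at rational times. So they converge to monotone functions, except possibly at the jump times of the limits.

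\emph{Step 1: the twins.} Let $s(t)$ be the limit of their starting parameter, and let $s^*=s_*+2\ell$, with $s_*$ as above. We consider $w$ for $s\le s^*$. By \eqref{eq:wmicro} and the Lipschitz bound, $w$ cannot increase by a fixed amount in a vanishing time. By the argument used for Lemma \ref{lem:nojump}, it cannot decrease in this way either. Hence $w$ converges uniformly to a continuous function $W\ge0$. By (F), $W$ is caloric where it is positive, and by \eqref{eq:wmicro}
\begin{equation}\label{eq:W}
\HH W\le-\tfrac12\,\delta_{s(t)}\,dt .
\end{equation}
We claim that
\begin{equation}\label{eq:Wpos}
W(t,s)>0\qquad\text{for }s(t+)<s\le s^* .
\end{equation}

First, if $W(t,s')>0$, then $W(t,\cdot)>0$ on $[s',s^*]$. To see this, consider the component of $\{W>0\}$, among times at most $t$, that contains $(t,s')$. By the maximum principle it reaches the initial time or the line $s=s^*$. Since $W$ is positive on this line and on $\{t_*\}\times(s_*,s^*]$, there is a path in the component from $(t,s')$ to $(t,s^*)$. In the region enclosed between this path and time $t$, the function $W$ cannot fall to half of its minimum on the path. Indeed, up to the first time at which it did, it would be caloric there, and the minimum principle would apply.

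If \eqref{eq:Wpos} failed, $W(t,\cdot)$ would therefore vanish on $(-\infty,s']$ for some $s'>s(t+)$. Test \eqref{eq:W} on $[t,t+h]$ against a smooth $\psi\ge0$ that is supported in $(-\infty,s')$ and equal to one near $s(t+)$. By the continuity of $W$ we get $0\le\int W(t+h,\cdot)\,\psi\le o(h)-h/2$, which is false. This proves \eqref{eq:Wpos}.

\emph{Step 2: the left limits are networks.} Fix $t\in(t_*,t_*+\theta]$. Take a compact parameter interval lying strictly between the left limits at $t$ of the ends of an edge. By \eqref{eq:Wpos}, there is $h>0$ such that it is free on every compact subinterval of $(t-h,t)$, for large $N$. By (F) the limit is caloric there. It follows that the limits at rational times converge, as time increases to $t$, to a separated figure $\Gamma_{t-}$.

In $\Gamma_{t-}$ only two arms of the same junction could meet improperly. At a junction of type I they would share a segment parallel to an axis, so that a density would vanish on an interval. For twins, $W$ would vanish at a point. Apply the strong maximum principle to the nonnegative caloric function $\rho^i$ or $W$. In both cases the two arms coincide over their whole common range. The far end of one then lies on the other, which separation forbids. So $\Gamma_{t-}$ is a network.

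\emph{Step 3: conclusion.} If $t_N\uparrow t$ slowly enough, then $\Gamma^N_{t_N}\to\Gamma_{t-}$. By Lemma \ref{lem:nojump}, $\Gamma^N_{t'_N}\to\Gamma_{t-}$ for every sequence $t'_N\to t$. The convergence is thus uniform and the limit is continuous. It satisfies (W1) and (W2).

Finally, test \eqref{eq:W} against $(1-|s-s(t)|/\eps)_+$. This is allowed because $s(t)$ is now known to be continuous and monotone. We have $\partial_sW=1-\rho_1^1-\rho_2^2$, and $0\le W\le\eps$ on the support of the test function. Hence
$$
\frac12\int_{t_*}^{t_*+\theta}\big(r_1^{1,\eps}+r_2^{2,\eps}\big)\,dt\le\eps^2+\eps\,[s(t_*+\theta)-s(t_*)] ,
$$
which gives (W3) at junctions of type II.
\end{proof}

Let $T^*$ be the supremum of the times $T$ such that the conclusion of Lemma \ref{lem:local} holds on $[0,T]$. Then $T^*>0$ by (P3). If $T^*<\infty$, the limit $\Gamma_{T^*-}$ exists, by (W1) and (W2). If it were separated, it would be a network by Step 2. Lemmas \ref{lem:nojump} and \ref{lem:local} would then extend the convergence beyond $T^*$. So the limiting family is maximal.

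\subsection{The junctions of type I}\label{sec:typeI}

Let $\tau_N^\delta$ be the first time at which $\Gamma^N_t$ is not $\delta$-separated.

\begin{lemma}\label{lem:product}
For a junction of type I, $i\in\{1,2\}$, $\eps\le\delta/8\le1$ and all large $N$, the averaged densities of $\Gamma^N$ satisfy
$$
\E\int_0^{\tau_N^\delta}r_0^{i,\eps}(t)\,r_i^{i,\eps}(t)\,dt\le C\eps ,
$$
where $C$ depends only on $\Gamma_0$.
\end{lemma}

\begin{proof}
In this proof time is not speeded up, and $\tau=N^2\tau_N^\delta$. For $a\in\{0,i\}$, let $n_a(u,k)$ be the indicator that the $k$th step of arm $a$ at time $u$ is in the direction $i$. Since first steps are distinct,
\begin{equation}\label{eq:never}
n_0(u,1)\,n_i(u,1)=0 .
\end{equation}

Let $K=\lfloor\delta N/2\rfloor$. Consider the random walk on $\{1,\dots,K\}$ that jumps to each neighbour at rate $1/2$, is reflected at $1$, and is killed when it jumps to $K+1$. Let $P_u(k)$ be its transition probability from $1$ to $k$. By the maximum principle for its differences, $P_u(k)$ is nonincreasing in $k$. Also $P_u(1)\le C(1+u)^{-1/2}$. For fixed $t$ and $u\le t$ put
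$$
F_a(u)=\sum_{k\le K}P_{t-u}(k)\,n_a(u,k)\in[0,1],\qquad F=F_0F_i .
$$

If the two arms were independent exclusion processes, closed at the junction, each $F_a$ would have the nonnegative drift $\frac12P_{t-u}(K)\,n_a(u,K+1)$. Then $F$ would be a submartingale. By Lemma \ref{lem:micro}, before $\tau$ the true generator differs from this one only through the transitions that move the junction. Such a transition interchanges two steps of one arm and shifts each arm by one place. As $P_{t-u}$ is monotone, both operations change $F$ by at most $CP_{t-u}(1)$.

Let $M_u$ count the moves of the junction up to time $u\wedge\tau$. By \eqref{eq:never}, $F(t)=0$ on $\{\tau>t\}$. Dynkin's formula between $u_0$ and $t\wedge\tau$ therefore gives
$$
\E\big[F(u_0);\,\tau>u_0\big]\le\PP[u_0<\tau\le t]+C\,\E\int_{u_0}^t(1+t-u)^{-1/2}\,dM_u .
$$

Take $t=u_0+\eps^2N^2$. By the local limit theorem, $P_{\eps^2N^2}(k)\ge c/(\eps N)$ for $k\le\eps N+1$. Hence $F(u_0)\ge c\,r_0^{i,\eps}r_i^{i,\eps}$. Now integrate over $u_0\ge0$. The first term on the right contributes at most $\eps^2N^2$. The second contributes at most $C\eps N\,\E M_\infty$, and $M_\infty\le CN$ because the total displacement of the junction is bounded. Dividing by $N^2$ gives the lemma.
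\end{proof}

By Fatou's lemma, the same bound holds for the limiting family, up to the first time at which it is not $2\delta$-separated. The bounds are summable over $\eps=2^{-n}$, so the integrals tend to zero almost surely. Letting $\delta\to0$ along a sequence gives (W3), and completes the proof of Theorem \ref{th:hydro}.

\section{Regularity and uniqueness}\label{sec:pde}

In this section we prove Theorem \ref{th:pde}. We fix a weak flow and $T<T^*$. Constants may depend on both.

\subsection{Two facts about the heat equation}

Let $s(t)$ and $b(t)$ be continuous and of bounded variation. Let $f$ be continuous, caloric for $s>s(t)$, Lipschitz in $s$, and equal to $b(t)$ at $s=s(t)$. Write
$$
r^\eps(t)=\eps^{-1}\big[f(t,s(t)+\eps)-b(t)\big].
$$
Test the equation against $\phi(t,s)\min\{1,(s-s(t))_+/\eps\}$. The term in which the time derivative falls on the cutoff is $O(\eps)$, since $|f-b|\le C\eps$ there. We find that $r^\eps$ converges weakly to a bounded function $r$, and that
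$$
\HH\big[(f-b)\one_{s>s(t)}\big]=-\one_{s>s(t)}\,db-\tfrac12\,r\,\delta_{s(t)}\,dt .
$$
Differentiating in $s$,
\begin{equation}\label{eq:ext}
\HH\big[\partial_sf\,\one_{s>s(t)}\big]=-\delta_{s(t)}\,db-\tfrac12\,r\,\delta'_{s(t)}\,dt .
\end{equation}

The second fact is a maximum principle for slopes.

\begin{lemma}\label{lem:slope}
Let $g$ be continuous on $D=\{t_1\le t\le t_2,\ s(t)\le s\le s^*\}$ and caloric inside, with $\partial_sg$ continuous near the side $s=s^*$. Suppose that $g(t,s(t))$ is nondecreasing, that $g(t_1,\cdot)$ is nonincreasing, and that $\partial_sg\le0$ on the side $s=s^*$. Then $\partial_sg\le0$ in $D$.
\end{lemma}

\begin{proof}
For $\eps>0$, the function $g-\eps s$ has no maximum on the side $s=s^*$. Letting $\eps\to0$, the maximum principle gives $g(t,s)\le g(t,s(t))$. Hence $g(t,s+h)-g(t,s)$ is nonpositive on the left side and on the bottom of its domain. On the right side it is at most $o(h)$. So it is at most $o(h)$ everywhere.
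\end{proof}

We shall apply these facts mainly to the following functions:
\begin{equation}\label{eq:f}
\begin{array}{lll}
\text{type I:}& f=X^i_i\ \ (i=1,2),& b=J^i;\\[2pt]
\text{type II:}& f=s-W=X^1_1+X^2_2,& b=s(t)=J^1+J^2 .
\end{array}
\end{equation}
They are nondecreasing in $s$. By \eqref{eq:starts}, $b-ks(t)$ is nondecreasing in $t$ for every $k\in[0,1]$.

\subsection{Regularity}

\begin{lemma}\label{lem:half}
There is $m<1$ such that, on $[0,T]$ and near the junction, the functions \eqref{eq:f} satisfy
\begin{equation}\label{eq:cone}
f(t,s)-b(t)\le m\,(s-s(t)).
\end{equation}
Moreover there is $K\ge1$ such that $|J(t)-J(t')|\le K|t-t'|^{1/2}$ on $[0,T]$.
\end{lemma}

\begin{proof}
Divide $[0,T]$ into short intervals $[t_1,t_2]$, on each of which a line $s=s^*$ lies inside the arm, near the junction. We argue by induction over these intervals, starting from (P2).

For type I, (P2) and the strong maximum principle give $\partial_sf<1$ at all interior points of the edge for $t>0$. Lemma \ref{lem:slope}, applied to $f-ms$ with $m$ close to one, gives $\partial_sf\le m$.

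For type II, fix $t\in[t_1,t_2]$ and compare $W$ with the function $s\mapsto c\,(s-s(t))$ on the rectangle $[t_1,t]\times[s(t),s^*]$. For small $c$, $W$ is the larger of the two on the parabolic boundary. So $W(t,s)\ge c\,(s-s(t))$, which is \eqref{eq:cone}.

Now let $t'<t$ be close, and put $h=(t-t')^{1/2}$ and $\Delta=b(t)-b(t')$. During $[t',t]$ the boundary stays to the left of $s(t')+\Delta$. Let $\psi$ be a smooth probability density of width $h$, supported in $s(t')+\Delta+(0,h)$. The time derivative of $\int f\psi$ is $-\frac12\int\partial_sf\,\psi'=O(1/h)$. Therefore
$$
b(t)\le\int f(t,\cdot)\,\psi\le\int f(t',\cdot)\,\psi+Ch\le b(t')+m(\Delta+h)+Ch ,
$$
and so $\Delta\le Ch/(1-m)$.
\end{proof}

The exponent $1/2$ is critical, and we must improve it. Fix $t_0\in(0,T]$. For an arm put
$$
Q_R=\{t_0-R^2\le t\le t_0,\ s(t)\le s\le s(t_0)+4KR\},\qquad R\le R_0:=\min\{\sqrt{t_0},R_1\},
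$$
where $R_1$ is so small that $Q_R$ lies inside the arm.

Let $f$ be caloric and nondecreasing in $s$, with boundary value $b$. Suppose that at each time its oscillation in $Q_R$ is at most $A$. Averaging against a density of width $R$, as above, gives
\begin{equation}\label{eq:osc}
b(t_0)-b(t_0-R^2)\le CA .
\end{equation}
So it is enough to show that slopes become small. The following lemma provides the decay.

\begin{lemma}\label{lem:decay}
There are $\theta,c\in(0,1)$, depending only on $K$, with the following property. Let $f$ be continuous on $Q_R$ and caloric inside, with boundary value $b$. Let $0<m\le1$ and $I=[t_0-R^2/2,\,t_0-R^2/4]$. Assume that
\begin{itemize}
\item[(a)] $b-ks(t)$ is nondecreasing for every $k\in[0,1]$;
\item[(b)] $\partial_sf\le m$ in $Q_R$, and $f(t,s')\ge f(t,s)-\theta mR$ for $s\le s'$;
\item[(c)] $\liminf_{\eps\to0}|I|^{-1}\int_Ir^\eps\,dt\le m/2$.
\end{itemize}
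Then $\partial_sf\le(1-c)m$ in $Q_{\theta R}$.
\end{lemma}

\begin{proof}
Put $z=m-\partial_sf\ge0$ and $Z(t,u)=\int_0^uz(t,s(t)+v)\,dv$. We show first that $z$ is of order $m$ at some interior point. Then we carry this bound back to the boundary.

Take $\psi$ supported in $[0,R]$, with $\psi(0)=\psi'(0)=0$, $|\psi'|\le C$ and $\psi''=\eps^{-1}\one_{[0,\eps]}+O(1/R)$. With $\psi$ evaluated at $s-s(t)$, we have
$$
d\int z\,\psi=\frac12\Big(\int z\,\psi''\Big)dt-\Big(\int z\,\psi'\Big)ds(t).
$$
This follows by translating $\psi$ slightly to the right and passing to the limit. By (W2) and Lemma \ref{lem:half}, the total variation of $s(t)$ on $I$ is at most $KR$. Hence
$$
\int_I(m-r^\eps)\,dt=\frac1\eps\int_IZ(t,\eps)\,dt\le CR\,\sup_{t\in I}Z(t,R).
$$
By (c), there are $c_1=c_1(K)\in(0,1)$ and $t_1\in I$ with $Z(t_1,R)\ge c_1mR$.

Take $\theta=c_1/4$. By (b), $Z(t_1,c_1R/4)\le c_1mR/2$. So $z(t_1,s(t_1)+u)\ge c_1m/2$ for some $u\in[c_1R/4,R]$.

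Let $s^*=s(t_0)+2KR$ and $t_2=t_0-R^2/8$. The curve $t\mapsto\min\{s^*,\,s(t_1)+u+2K\sqrt{t-t_1}\}$ stays at distance at least $c_1R/4$ from the boundary. Applying the parabolic Harnack inequality a bounded number of times along it, we get $z(t,s^*)\ge c_2m$ for $t\in[t_2,t_0]$, with $c_2=c_2(K)\in(0,1)$.

Let $B$ be a standard Brownian motion, and define
$$
\underline z(t,s)=c_2m\,\PP[B_{t-t_2}>s^*+R-s],\qquad \phi(t,s)=ms-\int_{-\infty}^s\underline z(t,y)\,dy .
$$
Then $\phi$ is caloric, $0\le\partial_s\phi\le1$ and $\partial_t\phi\le0$. By (a), the boundary value of $f-\phi$ is nondecreasing. Lemma \ref{lem:slope} on $[t_2,t_0]$ gives $\partial_sf\le m-\underline z$. Finally, $\underline z\ge cm$ in $Q_{\theta R}$.
\end{proof}

\begin{lemma}\label{lem:holder}
There are $\gamma'>0$ and $C$ such that $|J(t_0)-J(t_0-R^2)|\le CR\,(R/R_0)^{\gamma'}$ for all $t_0\in(0,T]$ and $R\le R_0$.
\end{lemma}

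\begin{proof}
\emph{Type II.} By (W3), $r=0$ for the function \eqref{eq:f}. By \eqref{eq:ext}, the function $\partial_sf\,\one_{s>s(t)}$ is a bounded nonnegative subsolution. It vanishes for $s<s(t_0)-KR$ during $[t_0-R^2,t_0]$. Comparison on a rectangle shows that its supremum on $Q_{R/2}$ is at most $1-c$ times its supremum on $Q_R$. We conclude by iteration and \eqref{eq:osc}.

\emph{Type I, first coordinate.} Since $r_0^{1,\eps}+r_0^{2,\eps}=1$, we have
$$
r_1^{1,\eps}\,r_2^{2,\eps}\le r_0^{1,\eps}\,r_1^{1,\eps}+r_0^{2,\eps}\,r_2^{2,\eps} .
$$
By (W3), the time integral of the left side tends to zero. We use the elementary inequality
\begin{equation}\label{eq:elem}
x+y\le1+x\,y_+\qquad(0\le x\le1,\ y\le1).
\end{equation}
Suppose that $m_1,m_2\in(0,1]$ bound the slopes of $X_1^1$ and $X_2^2$ in $Q_R$. Apply \eqref{eq:elem} to $r_1^{1,\eps}/m_1$ and $r_2^{2,\eps}/m_2$. It shows that hypothesis (c) of Lemma \ref{lem:decay} holds for one of the two arms. So one of the two bounds can be multiplied by $1-c$ in passing from $R$ to $\theta R$.

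Start from $m_1=m_2=1$ at $R_0$. At $R=\theta^lR_0$, one of the bounds is at most $(1-c)^{l/2}$. Suppose that it is $m_2$, the other case being symmetric. By \eqref{eq:osc},
$$
\Delta:=J^2(t_0)-J^2(t_0-R^2)\le C(1-c)^{l/2}R .
$$

\emph{Type I, second coordinate.} We now wish to repeat the argument for the pair $X_1^1$, $X_0^1$, but $X_0^1$ does not satisfy (a). To correct this, let $g$ be the bounded caloric function on $\{s>s_0(t),\ t>t_0-R^2\}$ with zero initial value and boundary value $J^2(t)-J^2(t_0-R^2)$. Then $0\le g\le\Delta$. Also $\partial_sg\le0$, by the proof of Lemma \ref{lem:slope}.

Put $f^*=X_0^1+g$. Its boundary value is $s_0(t)$ plus a constant, so (a) holds. Moreover $\partial_sf^*\le\rho_0^1\le1$, and $f^*(t,s')\ge f^*(t,s)-\Delta$ for $s\le s'$. The averaged boundary slope of $f^*$ is at most $r_0^{1,\eps}$. So (W3) and \eqref{eq:elem} again give (c) for one of $X_1^1$ and $f^*$.

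Starting from the bounds $1$ and $1$ on $Q_R$, we can therefore apply Lemma \ref{lem:decay} $n$ times, provided that
$$
\Delta\le\theta\,(1-c)^n\,\theta^nR .
$$
Fix $\kappa>0$ with $(\theta(1-c))^\kappa>(1-c)^{1/2}$. For large $l$ the condition holds with $n=\lfloor\kappa l\rfloor$. At the radius $R'=\theta^nR$, one of the two slopes is then at most $(1-c)^{n/2}$. Apply \eqref{eq:osc} to $X_1^1$, or to $X_0^1=f^*-g$. We obtain
$$
|J(t_0)-J(t_0-R'^2)|\le C\big[(1-c)^{n/2}R'+\Delta\big]\le C(1-c)^{n/2}R' .
$$
As $l$ varies, consecutive radii $R'=\theta^{l+\lfloor\kappa l\rfloor}R_0$ have bounded ratios. The lemma follows.
\end{proof}

We use the classical boundary estimate for the heat equation \cite[Ch.~IV]{Li}, in the following form. Suppose that $s(\cdot)$ and $b(\cdot)$ are H\"older continuous of exponent $\frac12+\alpha$ on $[t_1,t_2]$, with $0<\alpha<\frac12$. Let $f$ be a continuous caloric function with these boundary data. Then for $t>t_1$ its slope is locally H\"older continuous up to the boundary, with exponent $2\alpha$ in $s$ and $\alpha$ in $t$. This holds up to $t=t_1$ if $f(t_1,\cdot)$ is $C^{1,2\alpha}$.

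By Lemma \ref{lem:holder}, the densities are therefore H\"older continuous up to the junctions for $t>0$. Condition (W3) now gives \eqref{eq:law} at every positive time. This proves the first part of Theorem \ref{th:pde}. Together with \eqref{eq:cone}, it also shows that \emph{$\Gamma_t$ satisfies {\rm(P2)} and {\rm(P4)} for every $t\in(0,T^*)$}.

\begin{lemma}\label{lem:initial}
If a junction of $\Gamma_0$ satisfies \eqref{eq:law}, then $J$ is H\"older continuous on $[0,T]$ with an exponent larger than $1/2$.
\end{lemma}

\begin{proof}
We may take $\gamma<1$ in (P2). In the $i$-pair choose an arm with $r_a^i=0$ at time zero, and let $f=X_a^i$. Then $f(0,s)\le J^i(0)+C(s-s(0))^{1+\gamma}$.

Fix a small $t$ and put $s'=s(0)+K\sqrt t$. Since $\partial_sf\ge0$, on $[0,t]\times[s',s^*]$ the function $f$ lies below
$$
(u,s)\mapsto J^i(0)+C\,\E\big(K\sqrt t+|s-s'+B_u|\big)^{1+\gamma},
$$
which is caloric and has zero slope at $s'$. Hence $J^i(t)\le f(t,s')\le J^i(0)+Ct^{(1+\gamma)/2}$.

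To bound $|J(t_0)-J(t_0-R^2)|$ for small $t_0$, use this estimate when $R\ge t_0^{1/2+\gamma/4}$, and Lemma \ref{lem:holder} otherwise. In both cases the bound is a power of $R$ larger than one.
\end{proof}

\subsection{Uniqueness}

Let $\Gamma$ and $\bar\Gamma$ be two flows starting from a network that satisfies (P2) and (P4). These hypotheses hold again at all later times, so it suffices to show that the flows agree on some interval $[0,\tau]$. Let $d$ be the maximum of $|J(t)-\bar J(t)|$ over all junctions and all $t\le\tau$.

By the maximum principle, $|X-\bar X|\le Cd$ wherever both are defined. At a fixed interior parameter we even have $|X-\bar X|\le o(1)\,d$ as $\tau\to0$. We shall show that, for small $\tau$, each junction satisfies
\begin{equation}\label{eq:contract}
\sup_{t\le\tau}|J(t)-\bar J(t)|\le\kappa\,d\qquad\text{with }\kappa<1 .
\end{equation}
Then $d=0$, and the flows agree.

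\medskip
\noindent\textbf{Junctions that satisfy \eqref{eq:law} at time zero.}
By Lemma \ref{lem:initial} and the boundary estimate, there is $\alpha\in(0,\frac12)$ such that, for both flows, $J\in C^{1/2+\alpha}$ and $r_a^i\in C^\alpha$ on $[0,\tau]$. We may also assume that the initial densities are $C^{2\alpha}$.

Let $\mathcal S$ be the $C^{1/2}$ seminorm of $\bar J-J$ on $[0,\tau]$. Let $\mathcal D$ be the maximum of $|\bar r^i_a-r^i_a|$ over $[0,\tau]$, $i=1,2$, and $a$ in the $i$-pair. Put $\Xi=\tau^\alpha(\mathcal S+\mathcal D+d)$.

Fix an arm of the $i$-pair, and write $f=X^i$, $\rho=\rho^i$, $b=J^i$, $r=r_a^i$. Let $\chi(s)$ be a smooth cutoff that equals one near the junction and vanishes before the other end of the edge. Let $p_t$ be the heat kernel. For a constant $k$, apply \eqref{eq:ext} to $f-ks$, multiply by $\chi$, and use Duhamel's formula. Then let the space variable increase to $s(t)$, from the side on which the extended function vanishes. The jump relation for the double layer potential gives
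\begin{equation}\label{eq:volterra}
\begin{aligned}
r(t)-k={}&2\int_{s(0)}^\infty p_t(s(t)-y)\,\chi(y)\,[\rho(0,y)-k]\,dy-2\int_0^tp_{t-u}(z(u))\,d\mu(u)\\
&-\int_0^tp'_{t-u}(z(u))\,[r(u)-k]\,du+E(t).
\end{aligned}
\end{equation}
Here $z(u)=s(t)-s(u)$ and $\mu(u)=b(u)-ks(u)$, and $E$ collects the terms containing derivatives of $\chi$.

Fix $t\le\tau$ and take $k=r(t)$ for \emph{both} flows. We subtract the two identities term by term. With $h=t-u$, we have
$$
|z|+|\bar z|\le Ch^{1/2+\alpha},\qquad|z-\bar z|\le C\mathcal Sh^{1/2},\qquad|r(u)-k|\le Ch^\alpha .
$$
Since the coordinates of the junctions are monotone, we also have
$$
\int_0^th^{-1/2}\big(|dJ(u)|+|d\bar J(u)|\big)\le Ct^\alpha .
$$

In $E$ the kernel is smooth, because the derivatives of $\chi$ are supported away from the junction. After integrating by parts in space, we get $|E-\bar E|\le Ctd$.

In the first integral of \eqref{eq:volterra}, $|\rho(0,y)-k|\le C(|y-s(0)|^{2\alpha}+t^\alpha)$. Its derivative with respect to $s(t)$ is thus $O(t^{\alpha-1/2})$, and it changes by $O(\mathcal St^\alpha)$.

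In the third integral, $|p''_h|\le Ch^{-3/2}$ and $|p'_h(\bar z)|\le Ch^{\alpha-1}$. So it changes by at most
$$
\int_0^t|p'_h(\bar z)-p'_h(z)|\,|r(u)-k|\,du+\mathcal D\int_0^t|p'_h(\bar z)|\,du\le C(\mathcal S+\mathcal D)\,t^\alpha .
$$

For the second integral put $\nu=\bar\mu-\mu$ and $G(u)=p_h(z(u))-p_h(0)$. Its change is
$$
\int_0^t[p_h(\bar z)-p_h(z)]\,d\bar\mu+\int_0^tG\,d\nu+\int_0^tp_h(0)\,d\nu .
$$
The first term is $O(\mathcal St^\alpha)$, since $|p'_h|\le C/h$. For the second we use
$$
|G|\le Ch^{\alpha-1/2},\qquad|dG|\le Ch^{-1}|ds(u)|+Ch^{\alpha-3/2}\,du,\qquad|\nu(t)-\nu(u)|\le C\mathcal Sh^{1/2}.
$$
An integration by parts against $\nu(t)-\nu(u)$ shows that it is also $O(\mathcal St^\alpha)$. Only the last term remains. Writing $\mathcal I\phi(t)=2\int_0^tp_{t-u}(0)\,d\phi(u)$, we have proved that
\begin{equation}\label{eq:linear}
\bar r(t)-r(t)=-\mathcal I(\bar J^i-J^i)(t)+r(t)\,\mathcal I(\bar s-s)(t)+O(\Xi).
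\end{equation}

By \eqref{eq:law}, at each time $t$ one arm of the $i$-pair has $r(t)=0$. For this arm the left side of \eqref{eq:linear} is nonnegative, so $\mathcal I(\bar J^i-J^i)(t)\le C\,\Xi$. Exchanging the two flows gives the opposite inequality. Thus $|\mathcal I(\bar J-J)|\le C\,\Xi$ on $[0,\tau]$, no matter which arms realize the law.

Now \eqref{eq:linear} gives $\mathcal D\le C\,\Xi$. Abel's inversion formula
$$
\phi(t)=\int_0^tp_{t-u}(0)\,\mathcal I\phi(u)\,du\qquad(\phi(0)=0)
$$
gives $\mathcal S\le C\,\Xi$. For small $\tau$ it follows that $\mathcal S\le C\tau^\alpha d$, which implies \eqref{eq:contract}.

\medskip
\noindent\textbf{The other junctions.}
Let $k_i$ be the initial value of $r_i^i$. By (P2) and (P4), $k_1+k_2<1$. We claim that both flows satisfy
\begin{equation}\label{eq:leader}
r_1^1(t)=r_2^2(t)=0\qquad\text{for small }t>0 .
\end{equation}
For type II this is the law \eqref{eq:law}.

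For type I, let $\{i,j\}=\{1,2\}$ and $g(t,s)=X_i^i(t,s-2J^j(t))$. By \eqref{eq:starts}, $g$ is defined for $s\ge s_0(t)$ near the junction, and has the same boundary value as $X_0^i$. It is a subsolution, because $J^j$ is nondecreasing in $t$ and $X_i^i$ is nondecreasing in $s$. By (P4), $g<X_0^i$ at time zero on an interval $(s_0(0),s^*]$. The inequality persists at $s^*$ for a short time, and so $g\le X^i_0$ during this time. Hence $r_i^i\le r_0^i$, and \eqref{eq:law} gives \eqref{eq:leader}.

Now let $f=X_i^i$ and $\eta>0$. Since $|\bar s(t)-s(t)|\le d$, the caloric function
$$
V(t,s)=\bar f(t,s+d)-f(t,s)
$$
is defined for $s(t)\le s\le s^*$. By \eqref{eq:leader}, $\partial_sV\ge0$ on the left boundary for $t>0$. So the maximum of $V$ is attained at $t=0$ or at $s=s^*$.

Choose $s^*$ close to the junction, and then $\tau$ small. At $t=0$ we have $V\le(k_i+\eta)d$. At $s=s^*$ we have $V\le(k_i+2\eta)d$, since there $\partial_s\bar f$ is close to its initial value and $|\bar f-f|\le o(1)\,d$. Therefore
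$$
\bar J^i(t)\le\bar f(t,s(t)+d)\le J^i(t)+(k_i+2\eta)\,d .
$$
Exchange the two flows and sum over $i$. This gives \eqref{eq:contract} with $\kappa=k_1+k_2+4\eta$, which is less than one for small $\eta$. The proof of Theorem \ref{th:pde} is complete.

\section{From the exclusion processes to the Potts model}\label{sec:potts}

We now prove Theorem \ref{th:main}. Take the subsequence and the coupling of Theorem \ref{th:hydro}. By Theorem \ref{th:pde}, the limit is almost surely a maximal flow.

Fix $T<T^*$. The networks $\Gamma_t$, $t\le T$, are $\delta$-separated for a common $\delta>0$, so $\tau_N>T$ for large $N$. By Lemma \ref{lem:micro}, the configuration $\sigma_t^N$ is then the colouring defined by $\Gamma^N_t$, for all $t\le T$. For large $N$, the linear interpolation between corresponding edges of $\Gamma_t^N$ and $\Gamma_t$, parametrized proportionally to length, stays within distance $\eps$ of $\Gamma_t$. A cell at a larger distance therefore lies in the same grain for both networks. So $\mathcal E_N(T,\eps)$ occurs, which proves (i).

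Assume (P4). By Theorem \ref{th:pde}, two maximal flows agree as long as both are defined. They have the same lifetime, since a maximal flow with $T^*<\infty$ does not converge to a network at $T^*$. The flow in (i) is therefore deterministic and does not depend on the subsequence. Thus every subsequence has a further subsequence along which $\PP[\mathcal E_N(T,\eps)]\to1$, and (ii) follows. \qed

\end{document}
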